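\documentclass[a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\arccot}{arccot}

\newcommand{\tf}{\mathring{\mathrm{II}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\avg}[1]{\langle #1 \rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\title{On the Willmore conjecture in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The integral of the $n$-th power of the norm of the trace-free second fundamental form is a conformal invariant of closed hypersurfaces in $S^{n+1}$. Like the Graham-Witten energy, it extends the Willmore energy to higher dimensions. For every $n \geq 5$, we prove the conjecture of Guo, Li, and Wang on the minimum of this invariant for embeddings of $S^{1} \times S^{n-1}$. As an application, we show that its minimizers among all embedded hypersurfaces not diffeomorphic to the sphere are exactly the conformal images of $S^{1}(\sqrt{(n-1)/n}) \times S^{n-1}(\sqrt{1/n})$.
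\end{abstract}

\maketitle

\section{Introduction} \label{section:introduction}

The Willmore energy $\int_{\Sigma} (1 + H^{2}) \, da$ of a closed surface $\Sigma$ in $S^{3}$ is conformally invariant, and round spheres minimize it. Marques and Neves~\cite{MN} proved the Willmore conjecture in the following form: among embedded surfaces that are not spheres, the minimizers are the conformal images of the Clifford torus. It is natural to look for a counterpart of this theorem in higher dimensions.

One candidate for the functional is the Graham-Witten energy of even-dimensional submanifolds, which comes from the area renormalization~\cite{GW, GR}. Takeuchi~\cite{Takeuchi} computed its second variation at minimal submanifolds of Einstein manifolds. He found that round spheres are stable, but that the minimal Clifford hypersurfaces in $S^{2k+1}$ are unstable for $k = 2$ and $k \geq 4$. Moreover, this energy is unbounded below in dimension four~\cite{GR, Martino}.

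The other standard candidate is non-negative and defined in all dimensions. For a closed hypersurface $\Sigma$ in the unit sphere $S^{n+1}$ with trace-free second fundamental form $\tf$, set
\[
	\W(\Sigma) = \int_{\Sigma} |\tf|^{n} \, da.
\]
This is a conformal invariant~\cite{Chen}. If $n = 2$, then $\W / 2 + 2 \pi \chi(\Sigma)$ is the Willmore energy. Pinkall~\cite{Pinkall} bounded $\W$ from below in terms of Betti numbers. Guo, Li, and Wang~\cite{GLW} showed that the Clifford products
\[
	\Sigma_{k} = S^{k}\bigl(\sqrt{(n-k)/n}\bigr) \times S^{n-k}\bigl(\sqrt{k/n}\bigr), \qquad 1 \leq k \leq n-1,
\]
are stable critical points of $\W$. They conjectured that $\Sigma_{k}$ minimizes $\W$ among the embeddings of $S^{k} \times S^{n-k}$. Ni, Wang, and Xie~\cite[Section 3]{NWX}, who recently solved the minimization problem for flat tori, restate this conjecture. They also point out that it is not known which topological type has the least energy after the sphere.

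We prove the conjecture for $k = 1$ and answer the latter question, in all dimensions $n \geq 5$. Hypersurfaces are always smooth, closed, and connected. Put
\[
	\W_{0} = \W(\Sigma_{1}) = 2 \pi \sqrt{n-1} \, \Area(S^{n-1}).
\]

\begin{theorem} \label{thm:main}
Let $n \geq 5$, and let $\Sigma \subset S^{n+1}$ be an embedded hypersurface with $H_{1}(\Sigma; \mathbb{Z}_{2}) \neq 0$. Then $\W(\Sigma) \geq \W_{0}$. Equality holds if and only if $\Sigma$ is the image of $\Sigma_{1}$ under a conformal transformation of $S^{n+1}$.
\end{theorem}

From this we deduce the analogue of the theorem of Marques and Neves.

\begin{theorem} \label{thm:sphere}
Let $n \geq 5$. If an embedded hypersurface $\Sigma \subset S^{n+1}$ is not diffeomorphic to $S^{n}$, then
\[
	\int_{\Sigma} |\tf|^{n} \, da \geq 2 \pi \sqrt{n-1} \, \Area(S^{n-1}),
\]
with equality exactly for the conformal images of $\Sigma_{1}$.
\end{theorem}

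Note that the minimizer is the most unbalanced Clifford product. In contrast, the balanced one is extremal in the recently proved Solomon-Yau conjecture on the area of minimal hypersurfaces~\cite{OpenAI}.

Our proof does not use minimal hypersurfaces. Let $D$ be a domain bounded by $\Sigma$ with $H_{1}(D; \mathbb{Z}_{2}) \neq 0$, and let $f(p)$ be the radius at which a ball centered at $p$ first contains a non-trivial one-cycle of $D$. The function $f$ is $1$-Lipschitz. For a Clifford product, $\sin^{2}(f - r_{*})$ is a quadratic polynomial for some constant $r_{*}$. In general, we normalize $\Sigma$ conformally so that a truncation of $\sin^{2}(f - r_{*})$ is orthogonal to the linear functions. The second positive eigenvalue of the Laplacian on $S^{n+1}$ then gives a sharp inequality for the distribution of $f$. Morse theory turns it into a lower bound for a curvature integral over $\Sigma$, whose integrand we compare with $|\tf|^{n}$.

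The conformal normalization adapts the method of Hersch~\cite{Hersch} and Li and Yau~\cite{LY}. Counting critical points by curvature integrals goes back to Chern and Lashof~\cite{CL}, and was applied to $\W$ by Pinkall; by itself it yields about two thirds of $\W_{0}$. The pairing of critical points that we use is a simple case of Barannikov's~\cite{Barannikov}. A Morse inequality enters with an explicit multiplier $\lambda$, which is non-negative only for $n \geq 5$. We therefore do not treat $n = 3, 4$. Nor do we treat the conjecture of Guo, Li, and Wang for $2 \leq k \leq n-2$.

The plan of the paper is the following. Section~\ref{section:preliminaries} fixes notation and recalls the Morse theory of distance functions. In Section~\ref{section:critical-radius}, we study $f$ and derive the lower bound for a curvature integral. Section~\ref{section:one-variable} contains a sharp inequality in one variable. We combine these in Section~\ref{section:proof} to prove Theorem~\ref{thm:main}, and obtain Theorem~\ref{thm:sphere} in Section~\ref{section:applications}.

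\section{Preliminaries} \label{section:preliminaries}

Throughout, $n \geq 5$, $l = n - 1$, and $x_{\pm} = \max(\pm x, 0)$. Homology has coefficients in $\mathbb{Z}_{2}$ unless stated otherwise. We write $\omega$ for the volume of $S^{n+1}$, so that $\W_{0} = n \sqrt{l} \, \omega$. Set
\[
	I_{n} = \int_{0}^{\pi/2} \cos^{n} \tau \, d\tau, \quad
	\rho_{n} = \frac{\sqrt{l}}{n I_{n}}, \quad
	\lambda = 2 \rho_{n} - \frac{3}{2}, \quad
	M = \frac{l^{l/2}}{n^{n/2}}, \quad
	K = \frac{4}{n M}.
\]
We have $\rho_{5} = 3/4 < \rho_{6}$, $\rho_{n+2} / \rho_{n} = n / \sqrt{n^{2}-1} > 1$, and $\rho_{n} \to \sqrt{2/\pi} < 4/5$. Also $(l/n)^{l}$ decreases in $n$, and $(l/n)^{n} < e^{-1}$. Hence $0 \leq \lambda < 1/10$, with $\lambda = 0$ for $n = 5$, and
\begin{equation} \label{eq:constants}
	M \leq \frac{0.64}{\sqrt{n}}, \qquad
	\frac{1}{K} \leq 0.16 \sqrt{n}, \qquad
	\frac{2 \lambda I_{n}}{K} = \Bigl( \frac{l}{n} \Bigr)^{n/2} \Bigl( 1 - \frac{3}{4 \rho_{n}} \Bigr) < 0.04.
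\end{equation}
The number $M$ is the maximum of $\sin \tau \cos^{l} \tau$ on $[0, \pi/2]$. It is attained at $\tau_{*} = \arctan (1/\sqrt{l})$.

Let $\Sigma \subset S^{n+1}$ be an embedded hypersurface, $D$ the closure of a component of its complement, and $\nu$ the outward unit normal of $D$. Denote by $\kappa_{1} \geq \dots \geq \kappa_{n}$ the eigenvalues of $-d\nu$. Put $r_{i} = \arccot \kappa_{i} \in (0, \pi)$, $r_{0} = 0$, $r_{n+1} = \pi$, and $T_{i} = (r_{i}, r_{i+1})$. The map
\[
	\Psi \colon \Sigma \times (0, \pi) \to S^{n+1}; \quad (x, r) \mapsto (\cos r) x + (\sin r) \nu(x)
\]
has Jacobian $J = \prod_{i} |\cos r - \kappa_{i} \sin r|$. Set $m_{i} = \int_{T_{i}} J \, dr$ and
\[
	C_{i}(p) = \{ (x, r) \mid \Psi(x, r) = p, \ r \in T_{i}(x) \}.
\]
For a bounded measurable function $h$, the area formula gives
\begin{equation} \label{eq:area-formula}
	\int_{S^{n+1}} \sum_{(x, r) \in C_{i}(p)} h(x, r) \, dp = \int_{\Sigma} \int_{T_{i}} h J \, dr \, da.
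\end{equation}

Let $d_{p}$ be the distance from $p$ in $S^{n+1}$. We call $p$ \emph{generic} if $\pm p \notin \Sigma$ and $d_{p}|_{\Sigma}$ is a Morse function with distinct critical values. Generic points form an open set of full measure. Indeed, Sard's theorem gives non-degeneracy, and two critical values that coincide have different gradients as functions of $p$.

Let $p$ be generic. Then $(x, r) \in C_{i}(p)$ means that $x$ is a critical point of $d_{p}|_{\Sigma}$ of index $i$ and value $r$, at which $\nabla d_{p}$ points into $D$. Since $d_{-p} = \pi - d_{p}$, the total number of critical points of index $i$ is
\begin{equation} \label{eq:total-number}
	\# C_{i}(p) + \# C_{n-i}(-p).
\end{equation}
Morse theory on manifolds with boundary (see, for example, \cite{Laudenbach}) describes the homotopy type of $D_{r} = D \cap \{ d_{p} < r \}$ as $r$ grows. An $i$-cell is attached at each element of $C_{i}(p)$. The only other changes are a $0$-cell at $p$ and an $(n+1)$-cell at $-p$, when these points lie in $D$.

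For $1 \leq i \leq n-1$, let $P_{i}$ be the maximum of $\prod_{k} |t - \kappa_{k}|$ over $t \in [\kappa_{i+1}, \kappa_{i}]$. Then $J \leq P_{i} \sin^{n} r$ on $T_{i}$. The next estimate is of the type used in \cite{Pinkall}.

\begin{lemma} \label{lem:counting}
We have $P_{i} \leq c_{i} |\tf|^{n}$, where $c_{i} = c_{n-i} = n^{-n/2} ((n-i)/i)^{n/2 - i}$. If $\W(\Sigma) \leq \W_{0}$, then $\int_{\Sigma} P_{1} \, da \leq n M \omega$. In this case the average of $\# C_{1}(p)$ over $S^{n+1}$ is less than $2$, and that of $\# C_{i}(p)$ is less than $1/2$ for $2 \leq i \leq n-2$.
\end{lemma}

\begin{proof}
Let $g$ be the mean of $\kappa_{1}, \dots, \kappa_{i}$ minus the mean of $\kappa_{i+1}, \dots, \kappa_{n}$. The AM-GM inequality gives $P_{i} \leq i^{i} (n-i)^{n-i} n^{-n} g^{n}$, while $|\tf|^{2} \geq i (n-i) g^{2} / n$. This proves the first claim. The second follows from $c_{1} \W_{0} = n M \omega$. By \eqref{eq:area-formula}, the average of $\# C_{i}(p)$ is at most $2 I_{n} n M c_{i} / c_{1}$. Finally, $2 I_{n} n M = 2 \rho_{n}^{-1} (l/n)^{n/2} < 2$, and $c_{i} \leq c_{1} / l \leq c_{1} / 4$ for $2 \leq i \leq n-2$.
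\end{proof}

\section{Critical radius function} \label{section:critical-radius}

In this section, we assume that
\begin{equation} \label{eq:assumption}
	H_{1}(D) \cong \mathbb{Z}_{2}, \qquad \W(\Sigma) \leq \W_{0}.
\end{equation}
Both conditions are conformally invariant. The \emph{critical radius function} of $D$ is
\[
	f(p) = \inf_{z} \max_{x \in |z|} d_{p}(x),
\]
where $z$ runs over the singular cycles representing the generator of $H_{1}(D)$, and $|z|$ is the support of $z$. It is $1$-Lipschitz.

Define $s(\tau) = \sin^{2} \tau$ on $[0, \pi/2]$, and extend it by $0$ for $\tau \leq 0$ and by $1$ for $\tau \geq \pi/2$. Put
\[
	w = (n+2) s \bigl( 6 - (n+4) s \bigr), \qquad \tau_{1} = \arcsin \sqrt{6 / (n+4)}.
\]
Then $w$ is of class $C^{1}$, non-negative on $(-\infty, \tau_{1}]$, and negative on $(\tau_{1}, \infty)$. Its negative part $w_{-}$ is non-decreasing.

\begin{proposition} \label{prop:balancing}
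After replacing $D$ by its image under a conformal transformation, there exists $r_{*} \in \mathbb{R}$ such that
\begin{equation} \label{eq:balanced}
	\int_{S^{n+1}} s(f - r_{*}) \, dp = \frac{2 \omega}{n+2}, \qquad
	\int_{S^{n+1}} w(f - r_{*}) \, dp \geq 4 \omega.
\end{equation}
\end{proposition}

\begin{proof}
For any continuous function $f$, the first equation has a solution $r_{*}$. At a solution, $f - r_{*}$ takes some value in $(0, \pi/2)$ because the sphere is connected. So $r_{*}$ is unique, and it depends continuously on $f$ in the uniform norm.

For $v$ in the open unit ball of $\mathbb{R}^{n+2}$, consider the conformal transformation
\[
	\Phi_{v}(x) = \frac{1 - |v|^{2}}{|x + v|^{2}} (x + v) + v.
\]
The critical radius function $f_{v}$ of $\Phi_{v}(D)$ depends continuously on $v$. As $v \to \xi \in S^{n+1}$, the map $\Phi_{v}$ converges to the constant $\xi$ locally uniformly away from $-\xi$. Some representative of the generator avoids $-\xi$. On the other hand, $-\xi$ has a neighborhood whose intersection with $D$ is empty or contractible, and every representative has a point outside it. Hence $f_{v} \to d_{\xi}$ uniformly.

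Let $r_{v}$ be the number associated with $f_{v}$. The map $v \mapsto \int s(f_{v} - r_{v}) \, p \, dp$ extends continuously to the closed ball, and on the boundary it is a negative multiple of the identity. It therefore has a zero $v$, and we replace $D$ by $\Phi_{v}(D)$.

Now $F = s(f - r_{*})$ is Lipschitz, is orthogonal to the linear functions, and satisfies $|\nabla F|^{2} \leq 4 F (1 - F)$ almost everywhere. The second positive eigenvalue of the Laplacian on $S^{n+1}$ is $2(n+2)$. Thus
\[
	\int 4 F (1 - F) \, dp \geq 2 (n+2) \int \Bigl( F - \frac{2}{n+2} \Bigr)^{2} dp.
\]
This reads $(n+2)(n+4) \int F^{2} \, dp \leq 8 \omega$, which gives the second part of \eqref{eq:balanced}.
\end{proof}

From now on, $D$ and $r_{*}$ are as in Proposition~\ref{prop:balancing}. Define a function on $\Sigma$ by
\[
	G = \Bigl( \int_{T_{1}} w(r - r_{*}) J \, dr \Bigr)_{+} + \int_{T_{2}} w_{-}(r - r_{*}) J \, dr + \lambda (m_{1} + m_{n-1} - m_{0} - m_{n}).
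\]

\begin{proposition} \label{prop:lower-bound}
We have $\int_{\Sigma} G \, da \geq 4 \omega$.
\end{proposition}

\begin{proof}
Let $r \in T_{1}(x)$, and take an arc in $\Sigma$ through $x$ tangent to the principal direction of $\kappa_{1}$. Near $x$, the two open halves of this arc lie in the open ball $B$ with center $\Psi(x, r)$ and radius $r$. We call $(x, r)$ \emph{closing} if they lie in the same path component of $D \cap B$. The ball $B$ increases with $r$. Hence, for fixed $x$, the closing values of $r$ form a terminal subinterval of $T_{1}(x)$, possibly empty. Since $w$ changes sign only once, from $+$ to $-$, the integral of $w(r - r_{*}) J$ over this subinterval is at most the first term of $G$.

Let $p$ be generic. The $1$-cell attached at an element of $C_{1}(p)$ raises $\dim H_{1}(D_{r})$ by one if the element is closing, and leaves $H_{1}$ unchanged otherwise. This alternative is locally constant in $p$, so the set of closing pairs is measurable. The image of $H_{1}(D_{r})$ in $H_{1}(D)$ jumps at $r = f(p)$. Hence $f(p)$ is the value of a closing element of $C_{1}(p)$.

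For a regular value $r$, let $N_{1}(r)$ be the number of the other closing elements with value greater than $r$. Let $N_{2}(r)$ be the number of elements of $C_{2}(p)$ with value greater than $r$. Only a $2$-cell can lower $\dim H_{1}$, and it does so by at most one. Therefore
\[
	1 = \dim H_{1}(D) \geq \dim H_{1}(D_{r}) + \mathbf{1}_{\{ f(p) > r \}} + N_{1}(r) - N_{2}(r).
\]
If $f(p) < r$, then $H_{1}(D_{r}) \neq 0$. So $N_{1}(r) \leq N_{2}(r)$ in all cases. As $w_{-}$ is non-negative and non-decreasing, the sum of $w_{-}(r - r_{*})$ over the other closing elements is at most its sum over $C_{2}(p)$. It follows that
\[
	w(f(p) - r_{*}) \leq \sum_{\substack{(x, r) \in C_{1}(p) \\ \text{closing}}} w(r - r_{*}) + \sum_{(x, r) \in C_{2}(p)} w_{-}(r - r_{*}).
\]
By \eqref{eq:area-formula} and \eqref{eq:balanced}, the first two terms of $G$ have total integral at least $4 \omega$.

Finally, $H_{1}(\Sigma) \neq 0$ by the Mayer-Vietoris sequence. By the Morse inequalities, $d_{p}|_{\Sigma}$ then has at least as many critical points of index $1$ as of index $0$. With \eqref{eq:area-formula} and \eqref{eq:total-number}, this gives $\int_{\Sigma} (m_{1} + m_{n-1} - m_{0} - m_{n}) \, da \geq 0$. Since $\lambda \geq 0$, the proposition follows.
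\end{proof}

We also need bounds for the sizes of $w_{+}$ and $w_{-}$.

\begin{lemma} \label{lem:sizes}
We have
\[
	\int_{\mathbb{R}} w_{+} \, d\tau \leq K A_{+}, \qquad
	\int_{0}^{\pi} w_{-}(r - r_{*}) \sin^{n} r \, dr \leq K A_{-},
\]
where $(A_{+}, A_{-})$ is $(1.4, \, 2.2)$ for $n = 5$, $(1.4, \, 4.5)$ for $n = 6$, and $(1.9, \, n^{2}/9)$ for $n \geq 7$.
\end{lemma}

\begin{proof}
The first integral equals $\frac{3}{16} (n+2) (n \sin 2\tau_{1} - 2(n-4) \tau_{1})$. For $n = 5, 6$, it is less than $3.7$, $3.51$, while $K$ exceeds $2.79$, $2.57$, respectively. For $n \geq 7$, it is at most
\[
	\frac{1}{\cos \tau_{1}} \int_{0}^{\tau_{1}} w \cos \tau \, d\tau
	= \frac{24}{5} \cdot \frac{n+2}{n+4} \sqrt{\frac{6}{n-2}}
	\leq \frac{24}{5} \sqrt{\frac{6}{n}},
\]
which is less than $1.9 K$ by \eqref{eq:constants}.

For the second integral, we first locate $r_{*}$. For generic $p$, the number $f(p)$ is the value of an element of $C_{1}(p)$. So Lemma~\ref{lem:counting} and $t \leq \tan t$ give
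\[
	\int_{S^{n+1}} (\pi/2 - f)_{+} \, dp \leq n M \omega \int_{0}^{\pi/2} t \cos^{n} t \, dt \leq M \omega.
\]
Let $\tau_{0} = \arcsin \sqrt{2/(n+2)}$. Since $\tau_{0} < \tau_{1} \leq \pi/2 - \tau_{0}$, the function $s$ lies above its tangent line at $\tau_{0}$ on $(-\infty, \tau_{1}]$. Put $\tau' = \min(\pi/2 - r_{*}, \tau_{1})$. Then
\[
	s(f - r_{*}) \geq s\bigl( \tau' - (\pi/2 - f)_{+} \bigr)
	\geq \frac{2}{n+2} + s'(\tau_{0}) \bigl( \tau' - \tau_{0} - (\pi/2 - f)_{+} \bigr).
\]
Integrating and using \eqref{eq:balanced}, we get $\tau' \leq \tau_{0} + M$. On the other hand,
\[
	\tau_{1} - \tau_{0} \geq \frac{\sin \tau_{1} - \sin \tau_{0}}{\cos \tau_{0}}
	= \frac{1}{\sqrt{n}} \biggl( \sqrt{\frac{6(n+2)}{n+4}} - \sqrt{2} \biggr) > \frac{0.74}{\sqrt{n}} > M.
\]
For $n = 5$, we have $\tau_{1} - \tau_{0} - M > 0.955 - 0.564 - 0.287 > 0.1$. Hence $\pi/2 - r_{*} \leq \tau_{1} - \delta$, where $\delta = 0.1$ for $n = 5$ and $\delta = 0$ for $n \geq 6$.

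On $[\tau_{1}, \pi/2]$, we have $w_{-} = (n+2)(n+4) \sin^{2} \tau \sin(\tau + \tau_{1}) \sin(\tau - \tau_{1})$ and $\sin \tau \sin(\tau + \tau_{1}) \leq (1 + \cos \tau_{1})/2$. Beyond $\pi/2$, the function $w_{-}$ is constant. So the second integral is at most
\[
	(n+2)(n+4) \frac{1 + \cos \tau_{1}}{2} \, \Gamma(\delta), \qquad
	\Gamma(\delta) = \int_{\delta}^{\pi/2} \sin(t - \delta) \cos^{n} t \, dt.
\]
Here $\Gamma(0) = 1/(n+1)$, $\Gamma'(0) = -I_{n+1}$, and $\Gamma'' \leq 1$. For $n = 5$, this gives $\Gamma(0.1) < 0.1226$ and the bound $6.1 < 2.2 K$. For $n \geq 6$, it gives the bound $0.16 K \sqrt{n} \, (n+2)(n+4)/(n+1)$. The ratio of this to $K n^{2}$ decreases in $n$. It is less than $1/8$ for $n = 6$ and less than $1/9$ for $n = 7$.
\end{proof}

\section{Sharp inequality for trigonometric polynomials} \label{section:one-variable}

At a point where $\kappa_{2} = \dots = \kappa_{n}$, the estimate of $G$ reduces to the following statement.

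\begin{proposition} \label{prop:one-variable}
Let $\alpha \in \mathbb{R}$, $0 < L < \pi$, $\beta = \alpha + L$, and $j(\tau) = \sin(\tau - \alpha) \sin^{l}(\beta - \tau)$. Then
\begin{equation} \label{eq:one-variable}
	\Bigl( \int_{\alpha}^{\beta} w j \, d\tau \Bigr)_{+} + \lambda \int_{\beta - \pi}^{\beta} j \, d\tau \leq K \max_{[\alpha, \beta]} j.
\end{equation}
The inequality is strict unless $L = \pi/2$.
\end{proposition}

The rest of this section is the proof. Put $e_{k} = \sin^{k} \tau \cos^{n-k} \tau$ and $B_{k} = \int_{0}^{\pi/2} e_{k} \, d\tau$, so that $B_{0} = l B_{2} = I_{n}$ and $B_{1} = 1/n$. With respect to $e_{k} \, d\tau / B_{k}$, the functions $(n+2) s$ and $(n+2)(n+4) s^{2}$ have means $k+1$ and $(k+1)(k+3)$. Hence
\begin{equation} \label{eq:moments}
	\int_{0}^{\pi/2} w e_{k} \, d\tau = (k+1)(3-k) B_{k}.
\end{equation}

Fix $L$. The second integral in \eqref{eq:one-variable} equals $-2 I_{n} \cos L$, and only $N(\alpha) = \int_{\alpha}^{\beta} w j \, d\tau$ depends on $\alpha$. We have $N'(\alpha) = \int_{\alpha}^{\beta} w' j \, d\tau$. The function $w'$ is supported in $[0, \pi/2]$ and changes sign once, from $+$ to $-$. Moreover $\int w' e_{1} \, d\tau = 0$, by \eqref{eq:moments} and $e_{1}' = e_{0} - l e_{2}$. On $(0, \pi/2)$, consider the ratio
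\[
	\mathbf{1}_{[\alpha, \beta]} \, j / e_{1} = \mathbf{1}_{[\alpha, \beta]} (\cos \alpha - \sin \alpha \cot \tau)(\sin \beta - \cos \beta \tan \tau)^{l}.
\]
If $\alpha \geq 0$ and $\beta \geq \pi/2$, it is non-decreasing, so $N' \leq 0$. If $\alpha \leq 0$ and $\beta \leq \pi/2$, it is non-increasing, so $N' \geq 0$. Thus $N$ attains its maximum at some $\alpha$ between $0$ and $\pi/2 - L$. This maximum is non-negative, since $N = 0$ for $\beta \leq 0$. We may therefore drop the positive part in \eqref{eq:one-variable}, and assume that $[\alpha, \beta]$ either contains $[0, \pi/2]$ or is contained in it.

\medskip
\noindent\emph{The case $L \geq \pi/2$.}
Here $-\pi/2 < \alpha \leq 0$ and $\pi/2 \leq \beta < \pi$. So $j = \sum_{k=0}^{n} a_{k} e_{k}$ with all $a_{k} \geq 0$. Since $|j|$ has period $\pi$,
\[
	\int_{\beta - \pi}^{\beta} j \, d\tau \leq \int_{-\pi/2}^{\pi/2} j \, d\tau + 2 \int_{\pi/2}^{\beta} j \, d\tau.
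\]
On $[\pi/2, \beta]$ we have $w + 2\lambda = 4 - n^{2} + 2\lambda < 0$. So the left side of \eqref{eq:one-variable} is at most
\[
	\sum_{k=0}^{n} a_{k} B_{k} \bigl[ (k+1)(3-k) + (1 + (-1)^{k}) \lambda \bigr].
\]
The terms with $k \geq 3$ are non-positive, and $(3 + 2\lambda) I_{n} = 4 \sqrt{l} / n$ by the choice of $\lambda$. The sum is therefore at most
\[
	\frac{4}{n} \Bigl( \sqrt{l} \, a_{0} + a_{1} + \frac{a_{2}}{\sqrt{l}} \Bigr)
	= K \sum_{k=0}^{2} a_{k} e_{k}(\tau_{*}) \leq K j(\tau_{*}).
\]
Equality in \eqref{eq:one-variable} forces $a_{n} = 0$ and $j'(\tau_{*}) = 0$, that is, $\beta = \pi/2$ and $\alpha = 0$.

\medskip
\noindent\emph{The case $L < \pi/2$.}
Here $0 \leq \alpha < \beta \leq \pi/2$. Put $\gamma = \cos L$, $U = \int_{0}^{L} \sin^{n} \tau \, d\tau$, and $V = \int_{\alpha}^{\beta} j \, d\tau = n^{-1} \sin^{n+1} L - \gamma U$. We first claim that
\begin{equation} \label{eq:short}
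	N(\alpha) \leq 4 V + \gamma U = \frac{4}{n} \sin^{n+1} L - 3 \gamma U.
\end{equation}

Consider the probability measure on the quadrant $\xi, \eta > 0$ with density proportional to $\xi \eta^{l} \exp(-(\xi^{2} + 2 \gamma \xi \eta + \eta^{2})/2)$. Denote its mean by $\avg{\cdot}$ and its $L^{2}$-norm by $\| \cdot \|$. In the coordinates $\xi e^{i\beta} + \eta e^{i\alpha} = \varrho e^{i\tau}$, it is proportional to $\varrho^{n+1} e^{-\varrho^{2}/2} j(\tau) \, d\varrho \, d\tau$. Set
\[
	A = \sin \beta, \quad B = \sin \alpha, \quad C = \cos \beta, \quad
	u = A \xi + B \eta, \quad z = \xi (\xi + \gamma \eta).
\]
Since $u = \varrho \sin \tau$, $\avg{\varrho^{2}} = n+2$, and $\avg{\varrho^{4}} = (n+2)(n+4)$, we have $N(\alpha) / V = \avg{6 u^{2} - u^{4}}$.

Integration by parts gives $\avg{z h} = \avg{2 h + \xi \partial_{\xi} h}$ for every polynomial $h$, as well as
\[
	\avg{\eta (\eta + \gamma \xi)} = n, \qquad \avg{\eta (\xi + \gamma \eta)} = \avg{\eta / \xi} = U / V.
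\]
With $m = \gamma \avg{\xi \eta}$, we get $\|\xi\|^{2} = 2 - m$ and $\|\eta\|^{2} = n - m$, so $0 \leq m \leq 2$. We also get $\|z\|^{2} = 6 + \|\xi\|^{2}$ and $\avg{z u^{2}} = 2 \avg{u^{2} + A \xi u}$. Writing $-u^{4} = z^{2} - 2 z u^{2} - (u^{2} - z)^{2}$, we obtain
\begin{align*}
	N(\alpha) / V &= 4 + m + 2 C^{2} \|\xi\|^{2} + 2 B^{2} \|\eta\|^{2} - \|u^{2} - z\|^{2}, \\
	4 + \gamma U / V &= 4 + m + \gamma^{2} \|\eta\|^{2} \geq 4 + n \gamma^{2}.
\end{align*}
If $\gamma^{2} \geq 3/5$, then \eqref{eq:short} follows from $\max w = 9(n+2)/(n+4) \leq 4 + 3n/5$.

Suppose that $\gamma^{2} < 3/5$. As $\|\xi\|^{2} \leq \frac{2}{5} \|\eta\|^{2}$, it suffices to prove
\begin{equation} \label{eq:square}
	\|u^{2} - z\|^{2} \geq R \|\eta\|^{2}, \qquad R = \tfrac{4}{5} C^{2} + 2 B^{2} - \gamma^{2}.
\end{equation}
We may assume $R > 0$. Put $b = B - C \sin L$. The identity $\gamma^{2} = B^{2} + C^{2} + 2 B C \sin L$ gives
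\[
	R = B (B - 2 C \sin L) - \tfrac{1}{5} C^{2} \leq b^{2} - \tfrac{3}{5} C^{2}.
\]
Thus $B > 2 C \sin L$. It follows that $b > 0$ and $\gamma^{2} \geq (1 + 8 \sin^{2} L) C^{2}$, whence $C^{2} \leq 1/7$. From $B - A \gamma = -C \sin L$, we get
\[
	u^{2} - z = A b \, \eta (\xi + \gamma \eta) + (C \sin L)^{2} \eta^{2} - C^{2} z.
\]
The first two terms are non-negative. Moreover $\|\eta (\xi + \gamma \eta)\|^{2} \geq \avg{z \eta^{2}} = 2 \|\eta\|^{2}$ and $\|z\|^{2} \leq 8 \leq \frac{8}{3} \|\eta\|^{2}$. Hence
\[
	\|u^{2} - z\| \geq \bigl( \sqrt{2} \, A b - \sqrt{8/3} \, C^{2} \bigr) \|\eta\|.
\]
By the Cauchy-Schwarz inequality and $C^{2} \leq 1/7$,
\[
	\bigl( \sqrt{R} + \sqrt{8/3} \, C^{2} \bigr)^{2} \leq \bigl( R + \tfrac{3}{5} C^{2} \bigr) \bigl( 1 + \tfrac{40}{9} C^{2} \bigr) \leq b^{2} (2 - 2 C^{2}) = 2 A^{2} b^{2}.
\]
This proves \eqref{eq:square}, and hence \eqref{eq:short}.

Now put $a = \cot L$. We use \eqref{eq:short}, substitute $t = \cot(\beta - \tau)$, and divide by $\sin L$. It remains to show that
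\[
	h(a) = K \max_{t \geq a} \frac{t - a}{(1 + t^{2})^{n/2}} + 2 \lambda I_{n} a - \frac{4}{n (1 + a^{2})^{n/2}} + 3 a \int_{a}^{\infty} \frac{dt}{(1 + t^{2})^{n/2 + 1}}
\]
is positive for $a > 0$. The maximum is attained at the $t > 0$ with $n a t = l t^{2} - 1$, and its derivative in $a$ is $-(1 + t^{2})^{-n/2}$. It follows that $h(0) = h'(0) = 0$. Also $h(a)/a \to 2 \lambda I_{n} \geq 0$ as $a \to \infty$.

The variable $x = l t^{2}$ increases from $1$ to $\infty$ with $a$, and $1 + a^{2} = Q / (n^{2} x)$, where $Q = (l + x)(1 + l x)$. A computation gives
\begin{gather*}
	h - a h' = \frac{4 (\phi_{1} - \phi_{2})}{n (1 + a^{2})^{n/2}}, \qquad
	\phi_{1} = \sqrt{x} \Bigl( \frac{1 + l x}{n x} \Bigr)^{n/2}, \qquad
	\phi_{2} = 1 + \frac{n l (x-1)^{2}}{4 Q}, \\
	\frac{d}{dx} \log \frac{\phi_{1}}{\phi_{2}}
	= \frac{l (x-1)^{2}}{4 x Q^{2} \phi_{2}} \Bigl[ \frac{(n+4) l}{2} (l + x)(x - 1) - n^{2} (n-2) x \Bigr].
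\end{gather*}
The bracket is a convex quadratic polynomial that is negative at $x = 1$. So $\phi_{1} / \phi_{2}$ first decreases from $1$ and then increases to $\infty$. Since $(h/a)' = -(h - a h')/a^{2}$, the function $h/a$ first increases strictly from $0$ and then decreases strictly to a non-negative limit. Therefore $h > 0$, and Proposition~\ref{prop:one-variable} is proved.

\section{Proof of Theorem~\ref{thm:main}} \label{section:proof}

We first extend the estimate to arbitrary principal curvatures. Splitting $\kappa_{2}, \dots, \kappa_{n}$ may increase $G$, but it increases the corresponding multiple of $|\tf|^{n}$ by more.

\begin{proposition} \label{prop:pointwise}
In the setting of Section~\ref{section:critical-radius}, we have $G \leq 4 |\tf|^{n} / (n \sqrt{l})$ on $\Sigma$. If equality holds at a non-umbilic point, then $\kappa_{1} = 1/\sqrt{l}$ and $\kappa_{2} = \dots = \kappa_{n} = -\sqrt{l}$ there.
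\end{proposition}

\begin{proof}
At an umbilic point, $G = -\lambda (m_{0} + m_{n}) \leq 0$. At any other point, let $\bar{\kappa}$ be the mean of $\kappa_{2}, \dots, \kappa_{n}$, and set
\[
	g = \kappa_{1} - \bar{\kappa} > 0, \qquad
	y = \frac{\cot r - \bar{\kappa}}{g}, \qquad
	\epsilon_{i} = \frac{\kappa_{i} - \bar{\kappa}}{g}, \qquad
	\sigma = \sum_{i=2}^{n} \epsilon_{i}^{2}.
\]
Write $\epsilon = \epsilon_{2}$. Then $\sum_{i \geq 2} \epsilon_{i} = 0$, $0 \leq \epsilon \leq 1$, and $\sigma \geq l \epsilon^{2} / (n-2)$. Put
\[
	q = |1 - y| \prod_{i=2}^{n} |y - \epsilon_{i}|, \qquad
	\bar{q} = |1 - y| \, |y|^{l}, \qquad
	P = \max_{0 \leq y \leq 1} \bar{q} = \frac{l^{l}}{n^{n}}.
\]
We have $J \, dr = g^{n} q \, d\mu$, where $d\mu = \sin^{n} r \, dr$ has total mass $2 I_{n}$. Finally, set
\begin{equation} \label{eq:excess}
	Z = \Bigl( 1 + \frac{n \sigma}{l} \Bigr)^{n/2} - 1 \geq \frac{n^{2}}{2 l} \sigma + \frac{n^{3}}{8 (n-2)} \epsilon^{4}.
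\end{equation}
Since $|\tf|^{2} = g^{2} (l/n + \sigma)$, we have $c_{1} |\tf|^{n} = g^{n} P (1 + Z)$. As $K c_{1} = 4 / (n \sqrt{l})$, we must prove $G \leq K g^{n} P (1 + Z)$. Below, $w$ stands for $w(r - r_{*})$, and $\hat{P}_{i} = P_{i} / (g^{n} P)$.

\smallskip
\emph{The model.}
Take $\alpha = r_{1} - r_{*}$ and $\beta = \arccot \bar{\kappa} - r_{*}$. Then $\bar{q} \sin^{n} r$ is a constant multiple of $|j(r - r_{*})|$. Let $\bar{\chi}$ be equal to $\bar{q}$ on $\{ 0 < y < 1 \}$ and to $-\bar{q}$ elsewhere. Since $|j|$ has period $\pi$, Proposition~\ref{prop:one-variable} gives
\begin{equation} \label{eq:model}
	\Bigl( \int_{0 < y < 1} w \bar{q} \, d\mu \Bigr)_{+} + \lambda \int \bar{\chi} \, d\mu
	\leq K \max_{0 \leq y \leq 1} (\bar{q} \sin^{n} r) \leq K P.
\end{equation}

\smallskip
\emph{Comparison with the model.}
On $T_{1} = \{ \epsilon < y < 1 \}$, the AM-GM inequality gives $q \leq \bar{q}$. If $y^{2} > \sigma$, then $y$ lies outside $[\epsilon_{n}, \epsilon_{2}]$, and
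\[
	\prod_{i \geq 2} \Bigl( 1 - \frac{\epsilon_{i}}{y} \Bigr)
	= \prod_{i \geq 2} \Bigl( 1 - \frac{\epsilon_{i}}{y} \Bigr) e^{\epsilon_{i} / y}
	\geq \prod_{i \geq 2} \Bigl( 1 - \frac{\epsilon_{i}^{2}}{y^{2}} \Bigr)
	\geq 1 - \frac{\sigma}{y^{2}}.
\]
With $\theta = \min(2\sigma, 1)$, we therefore have, for all $y \neq 0$,
\begin{equation} \label{eq:comparison}
	q \, \mathbf{1}_{T_{0} \cup T_{1} \cup T_{n}} \geq \bar{q} \, (1 - \sigma / y^{2})_{+} \geq (1 - \theta) \bar{q} - \sigma \bar{q} \, (y^{-2} - 2)_{+}.
\end{equation}
Set
\[
	a_{n} = \frac{1}{(n-2) P}, \qquad
	b_{n} = \frac{1}{4P} \max_{y \geq 0} y^{n-4} (1 - 2 y^{2}) = 2^{1 - n/2} a_{n} \Bigl( \frac{n-4}{n-2} \Bigr)^{(n-4)/2}.
\]
The error $\sigma \bar{q} \, (y^{-2} - 2)_{+}$ is at most $\sigma b_{n} P$ for $y > 0$, since $y(1-y) \leq 1/4$. It is at most $5 \sigma b_{n} P$ for $y < 0$, since $|y| (1 + |y|) \leq 5/4$ when $2 y^{2} \leq 1$. The sequence $a_{n} = \frac{l}{n-2} (n/l)^{n}$ is decreasing, with $a_{5} < 4.07$, $a_{6} < 3.74$, and $a_{7} < 3.54$. Hence $b_{5} < 0.84$, and $b_{n} \leq 3.74 \cdot 2^{-n/2} < 0.47$ for $n \geq 6$.

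We use $q \leq \bar{q}$ where $w \geq 0$, and \eqref{eq:comparison} where $w < 0$. By Lemma~\ref{lem:sizes},
\begin{align*}
	\Bigl( \int_{T_{1}} w q \, d\mu \Bigr)_{+} &\leq (1 - \theta) \Bigl( \int_{0 < y < 1} w \bar{q} \, d\mu \Bigr)_{+} + K P (\theta A_{+} + \sigma b_{n} A_{-}), \\
	\int_{T_{2}} w_{-} q \, d\mu &\leq K P A_{-} \hat{P}_{2}.
\end{align*}
The last term of $G$ vanishes for $n = 5$. For $n \geq 6$, it is $\lambda g^{n} \int \chi \, d\mu$, where $\chi$ equals $q$ on $T_{1} \cup T_{n-1}$, $-q$ on $T_{0} \cup T_{n}$, and $0$ elsewhere. Using $q \leq \bar{q} \leq P$ on $T_{1}$, and \eqref{eq:comparison} for $y < 0$ and $y > 1$, we get
\[
	\chi \leq (1 - \theta) \bar{\chi} + P \bigl( \max(\theta, 5 \sigma b_{n}) + \hat{P}_{n-1} \bigr)
	\leq (1 - \theta) \bar{\chi} + P (2.4 \sigma + \hat{P}_{n-1}).
\]
Adding these estimates and using \eqref{eq:model} and \eqref{eq:constants}, we obtain
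\begin{equation} \label{eq:errors}
	\frac{G}{K g^{n} P} - 1 \leq 2 \sigma (A_{+} - 1) + A_{-} (\sigma b_{n} + \hat{P}_{2}) + 0.04 \, (2.4 \sigma + \hat{P}_{n-1}),
\end{equation}
where the last term is omitted if $n = 5$.

\smallskip
\emph{The error terms.}
On $T_{2}$, the AM-GM inequality gives
\[
	q \leq \bigl( (1 - \epsilon) + (\epsilon - y) \bigr) (\epsilon - y) \Bigl( y + \frac{\epsilon}{n-2} \Bigr)^{n-2}.
\]
Maximizing the two summands separately, we get
\[
	\hat{P}_{2} \leq a_{n} (1 - \epsilon) \epsilon^{n-1} + \frac{4 l}{(n-2)^{2}} \epsilon^{n}.
\]
Consequently,
\[
	\hat{P}_{2} \leq
	\begin{cases}
		\epsilon^{4} (4.07 - 2.29 \epsilon) \leq 2 \epsilon^{4} + 0.251 \epsilon^{2} \leq 2 \epsilon^{4} + 0.19 \sigma, & n = 5, \\
		\epsilon^{4} (3.74 \epsilon - 2.49 \epsilon^{2}) \leq 1.41 \epsilon^{4}, & n = 6, \\
		\epsilon^{4} (3.54 \epsilon^{2} - 2.58 \epsilon^{3}) \leq \epsilon^{4}, & n \geq 7.
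	\end{cases}
\]
In the same way, $\hat{P}_{n-1} \leq a_{n} (1 + |\epsilon_{n}|) |\epsilon_{n}|^{n-1}$. If $n \geq 6$ and $\sigma \leq 1/2$, this is at most $2.3 \sigma \leq Z$, because $\epsilon_{n}^{2} \leq \sigma$. If $\sigma \geq 1/2$, Lemma~\ref{lem:counting} gives $\hat{P}_{n-1} \leq 1 + Z$. In both cases $\hat{P}_{n-1} \leq Z + 2\sigma$.

For $n \geq 7$, we have $A_{-} b_{n} \leq 1.8$, since $n^{2} 2^{-n/2}$ is decreasing. So the right side of \eqref{eq:errors} is at most
\[
	\begin{cases}
		3.07 \sigma + 4.4 \epsilon^{4}, & n = 5, \\
		3.1 \sigma + 6.35 \epsilon^{4} + 0.04 Z, & n = 6, \\
		3.78 \sigma + n^{2} \epsilon^{4} / 9 + 0.04 Z, & n \geq 7.
	\end{cases}
\]
On the other hand, \eqref{eq:excess} gives
\[
	\begin{cases}
		Z \geq 3.125 \sigma + 5.2 \epsilon^{4}, & n = 5, \\
		0.96 Z \geq 3.45 \sigma + 6.48 \epsilon^{4}, & n = 6, \\
		0.96 Z \geq 3.92 \sigma + 0.12 n^{2} \epsilon^{4}, & n \geq 7.
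	\end{cases}
\]
Hence $G \leq K g^{n} P (1 + Z)$, and the inequality is strict if $\sigma > 0$.

If equality holds, then $\sigma = 0$ and both inequalities in \eqref{eq:model} are equalities. The first gives $L = \pi/2$, so $\bar{q} \sin^{n} r$ is maximal on $T_{1}$ at $r = r_{1} + \tau_{*}$. The second then gives $r_{1} + \tau_{*} = \pi/2$. Therefore $\kappa_{1} = \tan \tau_{*} = 1/\sqrt{l}$ and $\bar{\kappa} = -\sqrt{l}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to show that $\W(\Sigma) \leq \W_{0}$ forces $\Sigma$ to be a conformal image of $\Sigma_{1}$. The group $H_{1}(\Sigma)$ is the direct sum of the first homology groups of the two sides of $\Sigma$. So we can choose $D$ with $H_{1}(D) \neq 0$. Since $\dim H_{1}(D) \leq \# C_{1}(p)$ for generic $p$, Lemma~\ref{lem:counting} shows that \eqref{eq:assumption} holds. Normalize $D$ as in Proposition~\ref{prop:balancing}. Propositions~\ref{prop:lower-bound} and~\ref{prop:pointwise} give
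\[
	4 \omega \leq \int_{\Sigma} G \, da \leq \frac{4 \W(\Sigma)}{n \sqrt{l}} \leq \frac{4 \W_{0}}{n \sqrt{l}} = 4 \omega.
\]
So equality holds almost everywhere in Proposition~\ref{prop:pointwise}. By continuity, the principal curvatures are $1/\sqrt{l}, -\sqrt{l}, \dots, -\sqrt{l}$ on the closure of the set of non-umbilic points. This set is thus non-empty, open, and closed, and it equals $\Sigma$. By Cartan's classification of hypersurfaces with two constant principal curvatures~\cite[Chapter 3]{CR}, $\Sigma$ is congruent to $\Sigma_{1}$.
\end{proof}

\section{Applications} \label{section:applications}

We now remove the hypothesis on the first homology. The point is that critical points of index $2, \dots, n-2$ cost much more energy than those of index $1$.

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
By Theorem~\ref{thm:main}, it suffices to show that $\Sigma$ is diffeomorphic to $S^{n}$ if $\W(\Sigma) \leq \W_{0}$ and $H_{1}(\Sigma; \mathbb{Z}_{2}) = 0$.

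Let $2 \leq i \leq n-2$. By Lemma~\ref{lem:counting} and \eqref{eq:total-number}, there is a generic $p$ for which $d_{p}|_{\Sigma}$ has no critical point of index $i$. Hence $H_{i}(\Sigma; \mathbb{Z}) = 0$. The case $i = 2$ also shows that $\pi_{1}(\Sigma)$ is free. It is then trivial, because $H_{1}(\Sigma; \mathbb{Z}_{2}) = 0$. By Poincar\'e duality, $\Sigma$ is a simply connected integral homology sphere.

The theorems of van Kampen and Mayer-Vietoris now show that $D$ is simply connected and acyclic. A compact contractible smooth manifold of dimension at least six with simply connected boundary is diffeomorphic to a ball~\cite[Section 9, Proposition A]{Milnor}. Thus $\Sigma = \partial D$ is diffeomorphic to $S^{n}$.
\end{proof}

By conformal invariance, both theorems also hold for embedded hypersurfaces in $\mathbb{R}^{n+1}$ and in hyperbolic space. A stereographic image of $\Sigma_{1}$ is the tube of radius $1$ around a circle of radius $\sqrt{n}$ in $\mathbb{R}^{n+1}$. For $n \geq 5$, this tube therefore has the least energy among embedded hypersurfaces not diffeomorphic to the sphere, as Willmore's torus of revolution with radii $1$ and $\sqrt{2}$ does for surfaces.

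\begin{thebibliography}{99}

\bibitem{Barannikov}
S.~A. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. \textbf{21} (1994), 93--115.

\bibitem{CR}
T.~E. Cecil and P.~J. Ryan, \emph{Geometry of hypersurfaces}, Springer, New York, 2015.

\bibitem{Chen}
B.-Y. Chen, \emph{Some conformal invariants of submanifolds and their applications}, Boll. Un. Mat. Ital. (4) \textbf{10} (1974), 380--385.

\bibitem{CL}
S.-S. Chern and R.~K. Lashof, \emph{On the total curvature of immersed manifolds. II}, Michigan Math. J. \textbf{5} (1958), 5--12.

\bibitem{GR}
C.~R. Graham and N.~Reichert, \emph{Higher-dimensional Willmore energies via minimal submanifold asymptotics}, Asian J. Math. \textbf{24} (2020), 571--610.

\bibitem{GW}
C.~R. Graham and E.~Witten, \emph{Conformal anomaly of submanifold observables in AdS/CFT correspondence}, Nuclear Phys. B \textbf{546} (1999), 52--64.

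\bibitem{GLW}
Z.~Guo, H.~Li, and C.~Wang, \emph{The second variational formula for Willmore submanifolds in $S^{n}$}, Results Math. \textbf{40} (2001), 205--225.

\bibitem{Hersch}
J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem{Laudenbach}
F.~Laudenbach, \emph{A Morse complex on manifolds with boundary}, Geom. Dedicata \textbf{153} (2011), 47--57.

\bibitem{LY}
P.~Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem{MN}
F.~C. Marques and A.~Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. (2) \textbf{179} (2014), 683--782.

\bibitem{Martino}
D.~Martino, \emph{A duality theorem for a four dimensional Willmore energy}, arXiv preprint, 2023.

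\bibitem{Milnor}
J.~Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, Princeton, 1965.

\bibitem{NWX}
R.~Ni, P.~Wang, and Z.~Xie, \emph{On the Willmore energy of flat $n$-tori in $\mathbb{R}^{N}$ and Chen's conjecture for $n$-tori}, arXiv:2609.36491.

\bibitem{OpenAI}
OpenAI, \emph{The Solomon--Yau least-volume theorem}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Pinkall}
U.~Pinkall, \emph{Inequalities of Willmore type for submanifolds}, Math. Z. \textbf{193} (1986), 241--246.

\bibitem{Takeuchi}
Y.~Takeuchi, \emph{On the second variation of the Graham-Witten energy}, arXiv preprint, 2018.

\end{thebibliography}

\end{document}
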